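# Spectral sparsifiers with O(n log^δ n / ε²) edges in linear time

Claude

*Autonomous unpublished manuscript*

## Abstract

Hariharan and Panigrahi compute a cut sparsifier of an unweighted graph with $O(n\log n/\varepsilon^2)$ edges in expected $O(m)$ time. We keep this running time and strengthen the result in three ways. The graph may be weighted, the sparsifier is spectral, and it has $O(n\log^\delta n/\varepsilon^2)$ edges for any fixed $\delta>0$.

## 1. Introduction

For a weighted graph $G$, write $\mathcal E_G(f)=\sum_{uv\in E(G)}w_{uv}(f(u)-f(v))^2$. A reweighted subgraph $G'$ is an *$\varepsilon$-spectral sparsifier* if $|\mathcal E_{G'}(f)-\mathcal E_G(f)|\le\varepsilon\,\mathcal E_G(f)$ for all real functions $f$. A *cut sparsifier* need only satisfy this for $0/1$ functions.

### Previous results

| Source | Type | Input | Edges | Time |
|---|---|---|---|---|
| Hariharan–Panigrahi [HP]; see also [FHHP] | cut | unweighted | $O(n\log n/\varepsilon^2)$ | $O(m)$ |
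| Fung et al. [FHHP] | cut | polynomial weights | $O(n\log^2 n/\varepsilon^2)$ | $O(m)$ |
| Forster–de Vos [FV] | cut | weighted | $O(n\log n/\varepsilon^2)$ | $O(m\min\{\alpha(n)\log\frac mn,\log n\})$ |
| Koutis–Levin–Peng [KLP], fixed $\varepsilon$ | spectral | $m\ge n\log^{10+o(1)}n$ (exponent $8+o(1)$ if unweighted) | $O(n\log n)$ | $O(m)$ |
| Vaughn [Va] | spectral | weighted | $O(n/\varepsilon^2)$ | $O(\varepsilon^{-3}[m\log^2n+n\log^3n(\log\log n)^4])$ |

The size $O(n/\varepsilon^2)$ is due to Batson, Spielman and Srivastava [BSS] and is optimal even for cuts [ACK+]. Vaughn's algorithm improves on the near-linear-time constructions in [LS, JRT].

To our knowledge, no linear-time algorithm valid at all densities was known to give $o(n\log n)$ edges, even for cuts in unweighted graphs with fixed $\varepsilon$. Nor was one known to give $O(n\log n)$ edges for weighted cuts or for spectral approximation.

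### The new result

**Theorem 1.** Fix $\delta,c>0$. There is a randomized algorithm with the following guarantee. Given $\varepsilon\in(0,1)$ and a weighted graph with $n$ vertices and $m$ edges, it runs in expected $O(m)$ time. With probability at least $1-n^{-c}$ it returns an $\varepsilon$-spectral sparsifier with $O(n\log^\delta n/\varepsilon^2)$ edges. The implied constants do not depend on $\varepsilon$.

The paper [HP] asked for linear time on weighted graphs, and for $o(n\log n)$ edges in near-linear time. Theorem 1 achieves both at once, in linear time. Its size remains a factor $\log^\delta n$ above the optimum. Running Vaughn's algorithm on its output gives $O(n/\varepsilon^2)$ edges in expected time
$$O\big(m+\varepsilon^{-5}n\log^{2+\delta}n+\varepsilon^{-3}n\log^3n(\log\log n)^4\big).$$

**Model.** The input is simple and has no isolated vertices. We use a word RAM with $\Theta(\log n)$-bit words and random words. Weights are positive integers of at most $n^{O(1)}$ bits. As in [FV], operations on weights have unit cost. We only add, subtract and compare weights, and read their exponents and leading $O(\log n)$ bits. For unweighted or polynomially weighted graphs these are ordinary word operations.

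### Method and credits

Each round deletes a constant fraction of the edges and increases the weights of others. To choose them, we find a constant fraction of the edges whose normalized incidence vectors split into two terms. One is the gradient of a function with small $\ell_2$ norm, and the other is tiny on every edge. A signing with small degree errors and small adjacency norm controls the first term. Matrix concentration controls the rest. Expensive subroutines are run only on random subsamples.

Several ingredients come from earlier work:

- sparsification by repeated signing [BL, BST, RR, JRT];
- preserving degrees within expanders [CGP+];
- freezing of variables [Be];
- ball growing [Aw], and families of forests with small average load [Rä, Ma];
- weight windows [BK], and bootstrapping from a crude sparsifier [KLP].

## 2. Conventions and tools

Fix $\delta\le1/10$ and put $L=\lceil\log_2n\rceil$. We prove the theorem with exponent $5\delta$, which suffices. We assume that $n$ exceeds a large constant. "Whp" means with failure probability at most $n^{-c'}$, where the constant $c'$ is as large as we need.

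Some subroutines return an output only with probability $\Omega(1)$, and otherwise report that they were unsuccessful. For these, "whp" bounds the probability of returning an incorrect output.

For a vertex partition $P$, let $\mathrm{cut}_H(P)$ be the number of edges of $H$ between different parts.

**(T1) Matrix series.** Call a random vector $s$ *subgaussian* if $\mathbb E e^{\langle t,s\rangle}\le e^{\|t\|^2/2}$ for all $t$. By successive conditioning, this holds if each $s_i$ is either $0$ or a fresh uniform sign, with the choice determined by $s_1,\dots,s_{i-1}$.

For fixed matrices $A_i$ of dimensions $n^{O(1)}$, put
$$\sigma^2=\max\Big\{\Big\|\sum A_i^\top A_i\Big\|,\Big\|\sum A_iA_i^\top\Big\|\Big\},\qquad v=\max_{\|t\|=1}\Big\|\sum t_iA_i\Big\|_F .$$
If $s$ is subgaussian, then whp
$$\Big\|\sum s_iA_i\Big\|=O\big(\min\{\sigma\sqrt L,\ \sigma+vL^{3/2}\}\big).$$

For standard Gaussian coefficients, the two bounds hold in expectation by the noncommutative Khintchine inequality and by Bandeira, Boedihardjo and van Handel [BBH, Corollary 2.2 and Lemma 2.5]. Talagrand's comparison theorem [Ve, §8.5–8.6] transfers them to $s$. It states that for a bounded set $\mathcal T$ and a standard Gaussian vector $g$, with probability at least $1-2e^{-u^2}$,
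$$\sup_{t\in\mathcal T}|\langle t,s\rangle|=O\Big(\mathbb E\sup_{t\in\mathcal T}|\langle t,g\rangle|+u\sup_{t\in\mathcal T}\|t\|\Big).$$
Take $u=O(\sqrt L)$ and $\mathcal T=\{(x^\top A_iy)_i:\|x\|=\|y\|=1\}$, whose radius is at most $\min(\sigma,v)$.

**(T2) Expander decomposition.** Fix $\eta>0$. From an unweighted graph with $\mu$ edges, one can delete at most $\eta\mu$ edges so that every remaining component has conductance at least $\psi$. We use two versions:

- randomized, with $\psi=\Omega(\log^{-3}\mu)$, time $O(\mu\log^7\mu)$ and failure probability $1/\mathrm{poly}(\mu)$ [SW];
- deterministic, with $\psi=\mu^{-o(1)}$ and time $\mu^{1+o(1)}$ [CGL+].

Parallel edges are handled by subdividing them. By Cheeger's inequality, each remaining component $S$ satisfies
$$\min_a\sum_{x\in S}\deg_S(x)(\varphi(x)-a)^2\le2\psi^{-2}\mathcal E_S(\varphi).$$

**(T3) Bilu–Linial** [BL, Lemma 3.3]. Let $A$ be symmetric, with zero diagonal and rows of $\ell_1$ norm at most $D$, and let $\alpha\ge1$. If $|\mathbf 1_S^\top A\mathbf 1_{S'}|\le\alpha\sqrt{|S||S'|}$ for all disjoint $S,S'$, then $\|A\|=O(\alpha\log(2+D))$.

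**(T4) Tree splitting.** A rooted tree with maximum degree $\Delta$ and at least $s$ vertices splits, in linear time, into subtrees of between $s$ and $(\Delta+1)s$ vertices. Repeatedly detach a minimal full subtree with at least $s$ vertices, and join the remainder to the last one detached.

We also use expected linear-time maximum spanning forests [KKT]. The next lemma lets us compute partitions from subsamples.

**Lemma 2.** Let $H$ be a multigraph in which at most $N$ vertices meet non-loop edges. Let $H'$ keep each edge independently with probability $p$. There is a random variable $Z\ge0$ with $\mathbb EZ\le2N$ such that, simultaneously for all $P$,
$$\mathrm{cut}_H(P)\le\tfrac2p\big(\mathrm{cut}_{H'}(P)+Z\big).$$

*Proof.* If $b$ edges of $H$ and $b'$ edges of $H'$ leave a set $S$, then
$$\mathbb Ee^{pb/2-b'}\le e^{pb/2-pb(1-1/e)}\le1.$$
By Jensen's inequality, $Y=\max_S(pb/2-b')\ge0$ has expectation at most $N\ln2$. A uniformly random union of parts of $P$ cuts each edge between parts with probability $1/2$. Averaging over this union proves the claim with $Z=2Y$. ∎

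## 3. Removing the weights

Sections 3–6 describe one round, applied to a graph $G$ with $m$ edges. Let $c_0$ be the absolute constant in Lemma 4 below, and put
$$\tau=L^{-c_0-6},\qquad\Lambda_0=L^{2c_0+14}.$$
The round receives a number $\Lambda=2^J\ge\Lambda_0$ and a weighted forest $T$ on $V(G)$. Let $d$ be the largest power of two not exceeding $m/(nJ)$. We assume:

- **(H1)** $d\ge L^\delta$.
- **(H2)** $\mathcal E_T\le\mathcal E_G$.
- **(H3)** For at least half the edges $e$ of $G$, the ends of $e$ are joined in $T$ by edges of weight at least $dw_e/\Lambda$.

Section 7 supplies $T$ and $\Lambda$.

Write $w_e=\gamma_e\omega_e$, where $\gamma_e\in[1,2)$ and $\omega_e$ is a power of two, called the *class* of $e$. Let $p_u$ be column $u$ of the square root of the pseudoinverse of the Laplacian of $G$. For $e=uv$, put $\beta_e=\sqrt{\omega_e}(p_u-p_v)$.

For every unit vector $\xi$, the function $f(u)=\langle p_u,\xi\rangle$ has $\mathcal E_G(f)\le1$. In particular $\sum\beta_e\beta_e^\top\preceq I$. Changing each $w_e$ by $c_e\omega_e$ causes relative spectral error $\|\sum c_e\beta_e\beta_e^\top\|$. These vectors, and all vectors derived from them, appear only in the analysis.

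**Lemma 3.** In expected $O(m)$ time we can compute an unweighted multigraph $H$, possibly with loops, with these properties.

- Its edges correspond to at least half the edges of $G$, and edges sharing a node have the same class.
- It has $O(m/d)$ nodes and maximum degree at most $d$.
- There are vectors $z_x,r_e$ such that, whenever $e$ corresponds to $xy$,
$$\beta_e=z_x-z_y+r_e,\qquad\|r_e\|^2\le\tau/d,\qquad\sum_er_er_e^\top\preceq\tau I.\tag{1}$$

*Proof.* **Levels.** Give $e\in E(G)$ the level $j(e)=-\lfloor\log_\Lambda w_e\rfloor$, and give $t\in E(T)$ the level $j(t)=-\lfloor\log_\Lambda(w_T(t)/d)\rfloor$. A level contains $J$ classes. Let $E_0$ consist of the edges $e$ whose ends are joined in $T$ by edges of level at most $j(e)+1$. By (H3), $|E_0|\ge m/2$.

**Clusters.** Root the trees of $T$ and fix a preorder. Let $\rho(t)$ count the edges of level $j(t)$ on the path from the root through $t$. Choose $h$ uniformly from $\{1,\dots,2^L\}$, and let $2^{\nu_t}$ be the largest power of two dividing $\rho(t)+h$. Then $\Pr[\nu_t\ge a]\le2^{-a}$, so $\mathbb E\nu_t\le1$. Resample $h$ until $\sum_t\nu_t\le2n$.

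The *$j$-clusters* are the components formed by the tree edges with $j\ge j(t)+2+\nu_t$. For such an edge, put $a(t)=j-1-j(t)$, so that $a(t)>\nu_t$.

On a vertical path in a $j$-cluster, the edges with $a(t)=a$ have consecutive values of $\rho(t)+h$, none divisible by $2^a$. So any path in the cluster has fewer than $2^{a+1}$ such edges, and $\sum_t4^{-a(t)}\le2$ along the path. Moreover $w_T(t)/d\ge\Lambda^{a(t)}w_e$ whenever $j(e)=j$.

Let $f(t)$ denote the difference of $f$ across $t$. For $u,u'$ in one $j$-cluster and $j(e)=j$, Cauchy–Schwarz now gives
$$w_e(f(u)-f(u'))^2\le\frac2d\sum_{t\in\mathrm{path}(u,u')}(4/\Lambda)^{a(t)}\,w_T(t)f(t)^2.\tag{2}$$

**Nodes.** A *port* is an end of an edge of $E_0$. For each class, of level $j$ say, and each $j$-cluster, list the ports of that class in that cluster in preorder. Cut each list into consecutive groups of $d$ ports, the last possibly smaller. These groups are the nodes of $H$. Each $e\in E_0$ joins the groups containing its two ports.

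Lists with more than $d$ ports produce at most $4m/d$ nodes. Any other list produces one node. If that node meets a non-loop edge, the edge leaves the cluster. Its path in $T$ then leaves the cluster by an edge $t$ with
$$j(t)-1\le j\le j(t)+1+\nu_t.$$
Each $t$ accounts for at most $2J(3+\nu_t)$ such lists. The total is at most $10Jn\le10m/d$.

There remain the nodes that carry only loops. They are isolated from the rest of $H$, and we do not count them in the node bound. Loops are handled separately in Section 6, after which these nodes are discarded.

**Vectors.** The *anchor* of a node is the vertex of its first port. For a node $x$ of class $\omega$, set $z_x=\sqrt\omega\,p_{\mathrm{anchor}(x)}$, and define $r_e$ by (1).

Fix a unit vector $\xi$ and its function $f$. Then $\langle r_e,\xi\rangle^2$ is at most twice the sum, over the two ports of $e$, of the left side of (2) for that port and its anchor. By (H2), this is at most $32/(\Lambda d)$.

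The ports below a tree edge $t$ form an interval of each list, and at most two groups straddle the ends of this interval. So at most $2d$ port-to-anchor paths of each class use $t$. Summing (2) gives
$$\sum_e\langle r_e,\xi\rangle^2\le8J\sum_{a\ge1}(4/\Lambda)^a\le64J/\Lambda\le\tau .$$
This proves (1).

**Time.** All sorting is radix sorting of $O(\log n)$-bit keys. One depth-first search computes $\rho$. Union–find, run in order of level, computes $E_0$ and the cluster of each port. It takes $O(m)$ time because $m\ge nL^\delta$. ∎

For a unit vector $\xi$, put $\varphi_\xi(x)=\langle z_x,\xi\rangle$. By (1),
$$\mathcal E_H(\varphi_\xi)\le2+2\tau\le4.\tag{3}$$

## 4. Structure in the unweighted graph

Call a loopless multigraph *balanced* if it has $\mu=\Theta(m)$ edges, $N=O(m/d)$ nodes and maximum degree at most $d$. A partition $P$ is *$\alpha$-Poincaré* for $H$ if, for every $\varphi$,
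$$\mathrm{Var}_P(\varphi):=\sum_{S\in P}\min_a\sum_{x\in S}(\varphi(x)-a)^2\le\frac\alpha d\,\mathcal E_H(\varphi).$$
Put $K=\lceil L^{\delta/2}\rceil$.

**Lemma 4.** Let $H$ be balanced. In expected $O(m)$ time, with probability $\Omega(1)$, we can find a partition cutting at most half its edges, with either of these guarantees.

(a) Whp it is $L^{c_0}$-Poincaré, where $c_0$ is an absolute constant.

(b) If every component of $H$ has $L^{O(1)}$ edges, it is $L^\delta$-Poincaré.

*Proof.* Consider the following procedure.

1. Sample edges with probability $p$, and give up if there are more than $2p\mu$.
2. Apply (T2) to the sample, deleting at most $p\mu/16$ edges. Take the components as parts.
3. Make a singleton of every node whose remaining degree is below $p\mu/(16N)$.

At most $p\mu/8$ sampled edges are cut. By Lemma 2, at most $\mu/4+2Z/p$ edges of $H$ are cut. If $pd\to\infty$, then $\mathbb E[2Z/p]=o(\mu)$, so we succeed with probability at least $1/2-o(1)$. Cheeger's inequality and step 3 show that the partition is $O(1/(p\psi^2))$-Poincaré.

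For (b), take $p=1/K$ and run the deterministic algorithm on each component separately. It costs $L^{o(1)}$ per sampled edge and gives $\psi=L^{-o(1)}$. The Poincaré parameter is $KL^{o(1)}\le L^\delta$.

For (a), take $p=L^{-7}$ and use the randomized algorithm. Pad the sample with $\lceil p\mu\rceil$ disjoint dummy edges, so that the failure probability is polynomially small in $n$. This settles the case $d\ge L^8$.

If $d<L^8$, use (T4) to split $H$ into connected pieces of at most $s=(d+1)L^8$ nodes. Each piece either has at least $L^8$ nodes or is a whole component. Contract the pieces, run steps 1 and 2 ignoring loops, and pull the partition back. At most $N/L^8$ contracted nodes meet non-loop edges, so again $\mathbb E[2Z/p]=o(\mu)$.

Let $\bar\varphi$ equal, on each piece, the value of $\varphi$ at one fixed node of that piece. Then
$$\|\varphi-\bar\varphi\|^2\le s^2\mathcal E_H(\varphi),\qquad
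\mathcal E_H(\bar\varphi)\le2\mathcal E_H(\varphi)+4d\|\varphi-\bar\varphi\|^2,$$
and Cheeger's inequality gives $\mathrm{Var}_P(\bar\varphi)\le2s\psi^{-2}\mathcal E_H(\bar\varphi)$. Finally, $\mathrm{Var}_P(\varphi)\le2\mathrm{Var}_P(\bar\varphi)+2\|\varphi-\bar\varphi\|^2$. Since $s$, $d$ and $1/\psi$ are bounded by absolute powers of $L$, (a) follows. ∎

The loss $L^{c_0}$ in (a) is too large for direct use. We will either find small parts, to which (b) applies, or route many nodes cheaply to widely spread distributions.

An *outcome* for a multigraph $\Gamma$ is a triple $(P,U,\pi)$. Here $P$ is a vertex partition, $U$ is a distinguished part, possibly empty, and $\pi:U\to V(\Gamma)$ maps each vertex into its own component. We write "avg" for the average over a list of outcomes.

**Lemma 5.** Fix constants $k\ge0$, $\Delta\ge1$ and $\eta_0\in(0,1]$. Let $\Gamma$ have $N$ vertices and maximum degree at most $\Delta$. In expected $O(KN+1)$ time we can construct an implicit random list of $K^k$ outcomes such that, with $\lambda=(\log K)^{O(1)}$:

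(a) every part other than $U$ has $O(K^k)$ vertices;

(b) $\mathbb E\,\mathrm{avg}\,\mathrm{cut}_\Gamma(P)\le\eta_0N$;

(c) $\mathrm{avg}\sum_{x\in U}(\varphi(x)-\varphi(\pi x))^2\le\lambda\,\mathcal E_\Gamma(\varphi)$ for all $\varphi$;

(d) each vertex lies in the image of $\pi$ in at most $\lambda$ outcomes.

Properties (a), (c) and (d) always hold. Within the same time we can count, for every $x$, the outcomes with $x\in U$, and write out any one outcome.

*Proof.* We use induction on $k$. For $k=0$, take $U=V(\Gamma)$ and $\pi=\mathrm{id}$. For $k\ge1$, put $\eta=\eta_0/(10\Delta)$. We build $K$ forests in succession, *retiring* vertices that have been used too heavily.

**One forest.** Repeatedly grow a breadth-first ball among the unassigned, non-retired vertices. Stop at the first radius $i$ at which either $|B_i|\ge K$ (a *large* ball) or, failing that, $|B_{i+1}|\le(1+\eta)|B_i|$ (a *small* ball). Assign the vertices of $B_i$ to this ball. All radii are $O(\log K)$.

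At most $\eta\Delta N$ edges join two different small balls, as one sees by charging each such edge to the earlier ball. Attach every small ball adjacent to a large ball to one such ball. The unattached small balls and the retired singletons are *finished parts*.

Each large ball, together with its attachments, has a spanning tree of depth at most $\ell=O(\log K)$. Split these trees by (T4) into trees of between $K$ and $(\Delta+1)K$ vertices, each rooted at its top vertex. This gives the forest in $O(N)$ time. Let $\pi_i$ map each vertex of the $i$th forest to its root.

**Loads.** The *load* of a vertex in a forest is its number of descendants, including itself. Retire a vertex once its cumulative load reaches $K(\ell+1)/\eta$.

The loads in one forest sum to at most $N(\ell+1)$, so at most $\eta N$ vertices ever retire. A single load is at most $(\Delta+1)K$, so every cumulative load is $O(K\ell)$. A root has load at least $K$, so each vertex is a root $O(\ell)$ times. Cauchy–Schwarz along root paths gives
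$$\sum_{i=1}^K\sum_x(\varphi(x)-\varphi(\pi_ix))^2=O(K\ell^2)\,\mathcal E_\Gamma(\varphi).\tag{4}$$

**Children.** A *candidate* for forest $i$ is an edge $xy$ between two of its trees, regarded as an edge between $\pi_ix$ and $\pi_iy$. Its *route* consists of $xy$ and the two root paths, and has at most $2\ell+1$ edges. Over all forests, each edge of $\Gamma$ lies on $O(K\ell)$ routes.

Sample all candidates independently with probability $p=1/(\eta K)$. For a constant $C$, discard a sampled candidate if either of the following holds:

- its route contains an edge lying on more than $C\ell^2$ sampled routes, counted over all forests;
- one of its roots meets more than $C$ sampled candidates of the same forest.

Condition on a given candidate being sampled. The expected count is then $O(\ell)$ on each edge of its route, and $O(1)$ at each of its roots. By Markov's inequality and a union bound, it is discarded with probability at most $\eta$ when $C$ is large.

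Let $\Gamma_i$ consist of the roots and retained candidates of forest $i$. It has at most $N/K$ vertices and maximum degree at most $C$. Cauchy–Schwarz along routes gives
$$\sum_i\mathcal E_{\Gamma_i}(\varphi)=O(\ell^3)\,\mathcal E_\Gamma(\varphi).\tag{5}$$

Apply the induction hypothesis to each $\Gamma_i$ with constants $(k-1,C,1)$, and let $\lambda'$ be the resulting parameter. An outcome $(P',U',\pi')$ of $\Gamma_i$ gives an outcome of $\Gamma$ as follows. Pull $P'$ back by $\pi_i$ and add the finished parts. Set $U=\pi_i^{-1}(U')$ and $\pi=\pi'\circ\pi_i$.

**Verification.** Property (a) holds because trees have $O(K)$ vertices and finished parts have fewer than $K$. Property (d) holds with the bound $O(\ell\lambda')$.

For (c), split each difference at $\pi_ix$. Each root has $O(K)$ preimages, so (4) and (5) bound the average by
$$O(\ell^2)\mathcal E_\Gamma(\varphi)+\frac1K\sum_iO(K)\,\lambda'\mathcal E_{\Gamma_i}(\varphi)=O(\ell^3\lambda')\,\mathcal E_\Gamma(\varphi).$$

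For (b), at most $2\eta\Delta N$ edges leave finished parts. Every other cut edge is a candidate cut by $P'$. Apply Lemma 2 to the candidates of forest $i$. In expectation, averaged over the outcomes of $\Gamma_i$, at most $N/K$ retained candidates are cut. Also in expectation, at most $\eta p\Delta N$ sampled candidates are discarded, and $Z$ is at most $2N/K$. The total is therefore at most
$$2\eta\Delta N+\frac2p\Big(\frac{3N}K+\eta p\Delta N\Big)\le10\eta\Delta N=\eta_0N .$$

The forests and children take $O(KN)$ time, with route counts computed by subtree sums. Each of the $K$ recursive calls takes $O(N+1)$ expected time. Counts and outcomes are pulled back along the maps $\pi_i$ within the same bound. ∎

**Lemma 6.** Fix a constant $A$, and let $H$ be simple and balanced. In expected $O(m)$ time, with probability $\Omega(1)$, we can find one of the following.

**(P)** An $L^\delta$-Poincaré partition with $\Omega(m)$ edges inside its parts.

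**(S)** A node set $X$ spanning $\Omega(m)$ edges, for which there exist probability vectors $M_x$, $x\in X$, as follows. Each $M_x$ is supported on the component of $x$ and has entries at most $L^{-A}$. For all $\varphi$,
$$\sum_{x\in X}(\varphi(x)-\langle M_x,\varphi\rangle)^2\le\frac{L^\delta}d\,\mathcal E_H(\varphi).$$

*Proof.* Suppose first that $d\ge L^{A+1}$. Let $X$ consist of the nodes of degree at least $\mu/(2N)=\Omega(d)$. It spans at least $\mu/2$ edges. Let $M_x$ be uniform on the neighbours of $x$. Jensen's inequality gives (S).

Now suppose $d<L^{A+1}$. For a small constant $\eta$, colour the edges independently and uniformly with $q=\lceil\eta d\rceil$ colours. Use only the first $q'=\lceil q/K\rceil$ colours. In each of them, delete the edges at nodes whose degree in that colour exceeds $\Delta$. For a large constant $\Delta$, Markov's inequality shows that an edge of a given colour is deleted with probability at most $\eta$.

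Apply Lemma 5 to each of these $q'$ graphs, with $\eta_0=1$ and $k=\lceil2(A+1)/\delta\rceil$, and concatenate the lists. The expected time is $O(m+q'KN)=O(m)$. By Lemma 2,
$$\mathbb E\,\mathrm{avg}\,\mathrm{cut}_H(P)\le2q\,(N+\eta\mu/q+2N)\le\mu/16$$
when $\eta$ is small. So with probability at least $1/2$, the average cut is at most $\mu/8$.

Let $X$ be the set of nodes that lie in $U$ in at least half the outcomes. There are two cases.

*$X$ spans at least $\mu/2$ edges.* Let $M_x$ be the law of $\pi x$ in a uniformly random outcome, conditioned on $x\in U$. By (d), its entries are at most $2\lambda/K^k\le L^{-A}$. The colour classes are edge-disjoint, so (c) and Jensen's inequality bound the sum in (S) by $(2\lambda/q')\mathcal E_H(\varphi)$. Since $2\lambda/q'=O(\lambda K/d)\le L^\delta/d$, we have (S).

*$X$ spans fewer than $\mu/2$ edges.* Then, on average over outcomes, at least $\mu/4$ edges have an end outside $U$. If the average cut is at most $\mu/8$, then on average at least $\mu/8$ edges lie inside parts other than $U$. A uniformly random outcome has at least $\mu/16$ such edges with probability at least $1/16$. These edges form a balanced graph whose components have $O(dK^k)=L^{O(1)}$ edges. Lemma 4(b) gives (P). ∎

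## 5. Signing in linear time

**Lemma 7.** Let $F$ be a simple balanced bipartite graph with numbers $\gamma_e\in[1,2)$. In $O(m)$ time we can sample $\zeta\in\{0,\pm1\}^{E(F)}$ with these properties.

(i) Each $\zeta_e$ equals $-1$ with probability at least $1/3$.

(ii) Whp, all sums $|\sum_{e\ni x}\zeta_e\gamma_e|$ are $O(L^\delta\sqrt d)$, and so is the norm of the adjacency matrix with entries $\zeta_e\gamma_e$.

(iii) For either side of $F$, the edges split into blocks of size at most $L^3$, and the edges in a block have distinct ends on that side. After conditioning on part of the randomness, $\zeta_e=\zeta'_es_{B(e)}$. Here $B(e)$ is the block of $e$, the $\zeta'_e\in[-1,1]$ are fixed, and $s$ is subgaussian.

*Proof.* Round each $\gamma_e$ down to a multiple of $1/d$. This changes the quantities in (ii) by at most $1$.

**Case 1: $d>L^3$.** Process the edges in order, keeping the sum $\sum\zeta_e\gamma_e$ at each node. A node *freezes* when its sum reaches $8\sqrt d$ in absolute value. An edge with a frozen end gets $0$. Every other edge gets a fresh sign.

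Each sum is a martingale with final second moment at most $4d$, and it stays fixed after freezing. So a node freezes with probability at most $1/16$, which gives (i). All sums are $O(\sqrt d)$. The vector $\zeta$ is subgaussian, which gives (iii) with singleton blocks. The adjacency matrix has $\sigma=O(\sqrt d)$ and, as $F$ is simple, $v=O(1)$. By (T1) its norm is $O(\sqrt d)$ whp.

**Case 2: $d\le L^3$.** We first find a signing of small norm on most nodes, and then correct its degrees.

*Testing nodes.* Choose independent uniform signs $\zeta^0_e$. Let $A$ be the symmetric adjacency matrix with entries $\zeta^0_e\gamma_e$. Fix an even constant $k\ge12/\delta$, and put $\Theta=L^2(8kd)^{k/2}$.

Let $Q\in[L,2L)$ be a power of two. Draw $R$ independent vectors $\chi$, where $R$ is a large constant times $L/\log L$. Their entries are independent and uniform on the $Q$ odd integers in $(-Q,Q)$. *Keep* a node $x$ if $|(A^k\chi)_x|\le\Theta$ for all $R$ vectors.

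This takes $O(m)$ time. The matrix $dA$ is integral, and the entries of $(dA)^i\chi$ for $i\le k$ have $O(\log L)$ bits. At each node, pack the $R$ values as signed digits of one $O(L)$-bit integer. Multiplying all $R$ vectors by $dA$ then takes $O(1)$ word operations per edge. The threshold tests take $O(1)$ operations per node, by adding an offset to every field and masking the top bit of each field.

*Most nodes are kept.* A closed walk of length $2k$ contributes to $\mathbb E(A^{2k})_{xx}$ only if its steps can be paired so that paired steps use the same edge. There are at most $(2k)^k$ pairings and at most $d^k$ walks per pairing. Each walk contributes at most $4^k$. Hence
$$\mathbb E(A^k\chi)_x^2\le4L^2(8kd)^k .$$
By Markov's inequality, $x$ is rejected with probability at most $4R/L^2=o(1)$.

*Kept nodes have small diagonal entries.* Suppose $(A^k)_{xx}>\Theta$. Given the other entries of $\chi$, at most one value of $\chi_x$ passes the test at $x$. So $x$ is kept with probability at most $L^{-R}$. Thus, whp, every kept node has $(A^k)_{xx}\le\Theta$.

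*The norm.* Put $\alpha=L^{\delta/2}\sqrt d$. We claim that whp, for all sets $S,S'$ of kept nodes on opposite sides,
$$|\mathbf 1_S^\top A\mathbf 1_{S'}|\le\alpha\sqrt{|S||S'|}.\tag{6}$$
By Cauchy–Schwarz it suffices to treat nonempty $S,S'$ for which $S\cup S'$ is connected. Let $t=|S|+|S'|$.

If $t\le L$, take the unit vector $u=(\mathbf 1_S/\sqrt{|S|}+\mathbf 1_{S'}/\sqrt{|S'|})/\sqrt2$. The principal submatrix of $A^k$ on $S\cup S'$ is positive semidefinite and has trace at most $L\Theta$. By Jensen's inequality,
$$(u^\top Au)^k\le u^\top A^ku\le L\Theta .$$
So $|u^\top Au|\le L^{3/k}\sqrt{8kd}\le\alpha$, which is (6).

If $t>L$, we take a union bound over all connected sets, kept or not. At most $d\min(|S|,|S'|)$ edges join $S$ to $S'$. By Hoeffding's inequality, (6) fails with probability at most $2e^{-L^\delta t/16}$. There are at most $Nd^{2t}$ connected sets of size $t$. Since $d\le L^3$, the sum over $t>L$ is $n^{-\omega(1)}$. This proves the claim.

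Let $\bar A$ be $A$ with the rows and columns of rejected nodes set to zero. Splitting sets by side and using Cauchy–Schwarz extends (6), for $\bar A$, to all disjoint sets. By (T3),
$$\|\bar A\|=O(\alpha\log d)=O(L^\delta\sqrt d).$$

*The degrees.* Process the right nodes $y$ in order, choosing $s_y\in\{0,\pm1\}$. At each left node $x$, keep the partial sum $\sum_y\bar A_{xy}s_y$. Set $s_y=0$ if the sum at some neighbour has reached $L^\delta\sqrt d$ in absolute value. Otherwise let $s_y$ be a fresh sign.

All sums stay below $L^\delta\sqrt d+2$ in absolute value. By Azuma's inequality,
$$\Pr[s_y=0]\le2d\,e^{-L^{2\delta}/8}=o(1).$$
Independently, given $\bar A$, choose $s_x$ for the left nodes in the same way. For $e=xy$, set $\zeta_e=\zeta^0_es_xs_y$ if both ends are kept, and $\zeta_e=0$ otherwise.

Then $\Pr[\zeta_e=-1]=1/2-o(1)$, which gives (i). The signed adjacency matrix is $\mathrm{diag}(s)\,\bar A\,\mathrm{diag}(s)$, whose norm is at most $\|\bar A\|$. Its row sums are $s_x\sum_y\bar A_{xy}s_y$. This gives (ii).

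For (iii) on the left side, take the stars of the right nodes as blocks. Condition on $\zeta^0$, the kept set and the left values of $s$. The right values of $s$ then form a subgaussian vector. The other side is symmetric. ∎

## 6. One round

**Proposition 8.** Under (H1)–(H3), there is a *trial* taking expected $O(m)$ time with the following guarantee. With probability $\Omega(1)$ it returns a reweighted subgraph with at most $(1-\Omega(1))m$ edges, and otherwise it reports that it was unsuccessful. Whp, any returned graph has spectral error $O(L^{2\delta}/\sqrt d)$.

*Proof.* Apply Lemma 3. In each case below, the reweighting deletes $\Omega(m)$ edges in expectation, and therefore does so with probability $\Omega(1)$. We return the result only when it does. Note that a series $\sum s_iu_iv_i^\top$ has
$$\sigma^2\le\max\Big\{\max_i\|u_i\|^2\Big\|\sum v_iv_i^\top\Big\|,\ \max_i\|v_i\|^2\Big\|\sum u_iu_i^\top\Big\|\Big\}.\tag{7}$$

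**Step 1: loops.** Suppose at least half the edges of $H$ are loops. Delete or double each corresponding edge of $G$, independently and with equal probability. For these edges $\beta_e=r_e$. By (1), (7) and (T1), the error is $O(\tau\sqrt{L/d})$, and we stop.

Otherwise remove the loops and the nodes carrying only loops. What remains is balanced. Compute $P$ by Lemma 4(a), and keep only the edges inside its parts. By (3),
$$\mathrm{Var}_P(\varphi_\xi)\le4L^{c_0}/d\quad\text{for all unit vectors }\xi.\tag{8}$$
In particular $\|\beta_e\|^2=O(L^{c_0}/d)$ for every remaining edge.

**Step 2: parallel edges.** Pair up parallel edges greedily. Suppose at least half the remaining edges are paired. In each pair $e,e'$, move weight $\min(w_e,w_{e'})$ from one edge to the other, choosing the direction by an independent fair coin. This deletes an edge of the pair with probability at least $1/2$.

Orient $e$ and $e'$ alike, and put $u=\beta_e-\beta_{e'}=r_e-r_{e'}$. The two edges have the same class. So the pair contributes a random sign, times a coefficient at most $2$, times
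$$\beta_e\beta_e^\top-\beta_{e'}\beta_{e'}^\top=u\beta_e^\top+\beta_{e'}u^\top .$$
By (1) and (7), both resulting series have $\sigma^2=O(\tau L^{c_0}/d)=O(L^{-6}/d)$. By (T1) the error is $O(1/\sqrt d)$, and we stop.

Otherwise the unpaired edges form a simple balanced graph. Greedily choose a bipartite subgraph containing at least half of them.

**Step 3: decomposition.** Apply Lemma 6 to this bipartite graph with $A=c_0+6$, and put $\kappa=4L^\delta$. We obtain a balanced subgraph $F$ and vectors $g_x,a_e$ such that, for $e=xy\in E(F)$,
$$\beta_e=g_x-g_y+a_e,\qquad\sum_xg_xg_x^\top\preceq\frac\kappa dI,\qquad\|a_e\|^2=O(L^{-6}/d).\tag{9}$$

In case (P), let $F$ consist of the edges inside the new parts. Let $g_x$ be $z_x$ minus the mean of $z$ over the part of $x$, and let $a_e=r_e$. Then (9) follows from (1) and (3).

In case (S), let $F$ consist of the edges spanned by $X$, and set
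$$g_x=z_x-\sum_{x'}M_x(x')z_{x'},\qquad a_e=r_e+\sum_{x'}(M_x-M_y)(x')\,z_{x'}.$$
The bound on the $g_x$ follows from (S) and (3). The probability vectors $M_x$ and $M_y$ are supported in the same part of the partition $P$ from Step 1. Each has Euclidean norm at most $L^{-A/2}$. Subtracting the mean of $\varphi_\xi$ on that part and using (8), we get
$$|\langle M_x-M_y,\varphi_\xi\rangle|\le2L^{-A/2}\sqrt{\mathrm{Var}_P(\varphi_\xi)}\le4L^{-3}/\sqrt d .$$
This proves (9) in both cases. Since $F$ has maximum degree at most $d$, (9) also gives
$$\sum_ea_ea_e^\top\preceq(2+4\kappa)I.\tag{10}$$

**Step 4: signing.** Apply Lemma 7 to $F$, and replace $w_e$ by $(1+\zeta_e)w_e$ on its edges. Put $c_e=\zeta_e\gamma_e$, and orient the edges from left to right. Expanding $\sum c_e\beta_e\beta_e^\top$ by (9) gives three kinds of terms.

*The $gg$ term.* Let $\mathsf G$ be the matrix with rows $g_x^\top$, so that $\|\mathsf G\|^2\le\kappa/d$. This term is $\mathsf G^\top(D_c-A_c)\mathsf G$, where $D_c$ and $A_c$ are the signed degree and adjacency matrices. By (ii), its norm is $O(\kappa L^\delta/\sqrt d)$.

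*The $ga$ terms.* Up to sign, transposition and exchange of sides, each of these is $\mathsf G^\top W$. Here $W=\sum_ec_e\mathbf 1_{x(e)}a_e^\top$, and $x(e)$ is the left end of $e$. Condition as in (iii) and put $c'_e=\zeta'_e\gamma_e$. Then
$$W=\sum_Bs_BW_B,\qquad W_B=\sum_{e\in B}c'_e\mathbf 1_{x(e)}a_e^\top .$$

The left ends within a block are distinct, so by (10),
$$\sum_BW_B^\top W_B=\sum_e(c'_e)^2a_ea_e^\top\preceq O(\kappa)I.$$
Next, $W_BW_B^\top$ is at most $\|W_B\|_F^2=O(L^{-3}/d)$ times the coordinate projection onto the left ends of $B$. Each node meets at most $d$ blocks, so $\sum_BW_BW_B^\top\preceq O(L^{-3})I$. Hence $\sigma=O(\sqrt\kappa)$.

For $\|t\|=1$, Cauchy–Schwarz in each row gives
$$\Big\|\sum_Bt_BW_B\Big\|_F^2\le\sum_x\Big(\sum_{e\ni x}t_{B(e)}^2\Big)\Big(\sum_{e\ni x}4\|a_e\|^2\Big)=O(L^{-6})\sum_et_{B(e)}^2=O(L^{-3}).$$
Hence $vL^{3/2}=O(1)$. By (T1), $\|W\|=O(\sqrt\kappa)$ whp, so $\|\mathsf G^\top W\|=O(\kappa/\sqrt d)$.

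*The $aa$ term.* Under the same conditioning, this term is $\sum_Bs_BY_B$ with $Y_B=\sum_{e\in B}c'_ea_ea_e^\top$. We have
$$Y_B^2\preceq4\Big(\sum_{e\in B}\|a_e\|^2\Big)\sum_{e\in B}a_ea_e^\top .$$
By (9) and (10), $\sigma^2=O(\kappa L^{-3}/d)$. By (T1), the norm is $O(\sqrt{\kappa/d})$ whp.

The total error is $O(\kappa L^\delta/\sqrt d)=O(L^{2\delta}/\sqrt d)$. ∎

A *round* repeats trials until one returns a graph, and so takes expected $O(m)$ time. Weights remain integers, and the maximum weight at most doubles.

## 7. Proof of Theorem 1

If $m\le nL^{5\delta}/\varepsilon^2$, return $G$. Otherwise make two passes, each starting from the input $G$. The first pass only supplies a forest for the second. Write $G'$ for the current graph and $m'$ for its number of edges.

**First pass.** Perform rounds while $x=m'/n$ exceeds $L$. In each round, let $T$ be a maximum spanning forest of $G'$. Let $\Lambda$ be the least power of two that is at least $\max(x,\Lambda_0)$.

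Then $J=O(\log x)$ and $d=\Omega(x/\log x)$, which gives (H1). Hypothesis (H2) is immediate. Hypothesis (H3) holds for every edge, by the cycle property of maximum spanning forests and the inequality $d\le\Lambda$.

Since $x$ decreases geometrically, the errors sum to
$$O\Big(L^{2\delta}\sum_{\text{rounds}}\sqrt{(\log x)/x}\Big)=O\big(L^{2\delta}\sqrt{(\log L)/L}\big)=o(1).$$
We obtain an $o(1)$-spectral sparsifier $G_1$ of $G$ with at most $nL$ edges.

**Second pass.** Let $T$ be a maximum spanning forest of $G_1$ with all weights halved. Let $\Lambda$ be the least power of two that is at least $\Lambda_0$, so that $J=O(\log L)$. Keep both fixed, and perform rounds while $m'>nL^{5\delta}/\varepsilon^2$.

In every round $d\ge m'/(2nJ)$, which gives (H1). As long as (H2) and (H3) hold, the geometric decrease of $m'$ bounds the accumulated error by
$$O\Big(L^{2\delta}\sum_{\text{rounds}}\sqrt{nJ/m'}\Big)=O\big(\varepsilon L^{-\delta/2}\sqrt{\log L}\big)=o(\varepsilon).\tag{11}$$

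We verify (H2) and (H3) by induction on the rounds. By (11) for the earlier rounds,
$$\tfrac12\mathcal E_{G_1}\le\mathcal E_{G'}\le2\mathcal E_{G_1}.$$
This gives (H2). It also shows that $G'$ and $T$ have the same components.

Let $b(e)$ be the least weight on the path in $T$ between the ends of $e$. For $t>0$, the edges with $b(e)<1/t$ are exactly those cut by the partition into components of the tree edges of weight at least $1/t$. The weight cut by a partition is half the sum of the cut weights of its parts. It is therefore at most twice as large in $G'$ as in $G_1$. Integrating over $t$ gives
$$\sum_{e\in E(G')}\frac{w_{G'}(e)}{b(e)}\le2\sum_{e\in E(G_1)}\frac{w_{G_1}(e)}{b(e)}\le4nL,$$
where the last step uses $b(e)\ge w_{G_1}(e)/2$ for edges of $G_1$.

By Markov's inequality, at least half the edges of $G'$ satisfy
$$b(e)\ge\frac{m'}{8nL}\,w_{G'}(e)\ge\frac d\Lambda\,w_{G'}(e).$$
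This is (H3). By (11), the final graph is an $\varepsilon$-spectral sparsifier of $G$. It has at most $nL^{5\delta}/\varepsilon^2$ edges.

**Time and failure probability.** The running time and progress of a trial depend only on (H1) and on the condition $|E_0|\ge m'/2$ in Lemma 3. We check that condition and halt if it fails, which can happen only after an earlier whp guarantee has failed.

Edge counts decrease geometrically in each pass, so the total expected time is $O(m)$. The expected number of trials is $O(\log n)$. Given a correct history, each trial returns an inaccurate graph with probability at most $n^{-c'}$. For a large enough constant $c'$, the overall failure probability is at most $n^{-c}$. ∎

## References

- [ACK+] A. Andoni, J. Chen, R. Krauthgamer, B. Qin, D. Woodruff, Q. Zhang. On sketching quadratic forms. ITCS 2016.
- [Aw] B. Awerbuch. Complexity of network synchronization. J. ACM, 1985.
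- [BBH] A. Bandeira, M. Boedihardjo, R. van Handel. Matrix concentration inequalities and free probability. Invent. Math., 2023. arXiv:2108.06312.
- [Be] J. Beck. An algorithmic approach to the Lovász local lemma I. Random Structures & Algorithms, 1991.
- [BK] A. Benczúr, D. Karger. Randomized approximation schemes for cuts and flows in capacitated graphs. SIAM J. Comput., 2015.
- [BL] Y. Bilu, N. Linial. Lifts, discrepancy and nearly optimal spectral gap. Combinatorica, 2006.
- [BSS] J. Batson, D. Spielman, N. Srivastava. Twice-Ramanujan sparsifiers. arXiv:0808.0163.
- [BST] N. Bansal, O. Svensson, L. Trevisan. New notions and constructions of sparsification for graphs and hypergraphs. arXiv:1905.01495.
- [CGL+] J. Chuzhoy, Y. Gao, J. Li, D. Nanongkai, R. Peng, T. Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. FOCS 2020. arXiv:1910.08025.
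- [CGP+] T. Chu, Y. Gao, R. Peng, S. Sachdeva, S. Sawlani, J. Wang. Graph sparsification, spectral sketches, and faster resistance computation, via short cycle decompositions. FOCS 2018.
- [FHHP] W. S. Fung, R. Hariharan, N. Harvey, D. Panigrahi. A general framework for graph sparsification. SIAM J. Comput., 2019.
- [FV] S. Forster, T. de Vos. Faster cut sparsification of weighted graphs. arXiv:2112.03120.
- [HP] R. Hariharan, D. Panigrahi. A linear-time algorithm for sparsification of unweighted graphs. arXiv:1005.0670.
- [JRT] A. Jambulapati, V. Reis, K. Tian. Linear-sized sparsifiers via near-linear time discrepancy theory. arXiv:2305.08434.
- [KKT] D. Karger, P. Klein, R. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. J. ACM, 1995.
- [KLP] I. Koutis, A. Levin, R. Peng. Faster spectral sparsification and numerical algorithms for SDD matrices. arXiv:1209.5821.
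- [LS] Y. T. Lee, H. Sun. An SDP-based algorithm for linear-sized spectral sparsification. STOC 2017.
- [Ma] A. Mądry. Fast approximation algorithms for cut-based problems in undirected graphs. FOCS 2010.
- [Rä] H. Räcke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.
- [RR] V. Reis, T. Rothvoss. Linear size sparsifier and the geometry of the operator norm ball. SODA 2020.
- [SW] T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
- [Va] T. Vaughn. Linear-size spectral sparsification by sign descent. arXiv:2611.27907.
- [Ve] R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.
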